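\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{problem*}{Gromov's Multiplicity Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sym}{\mathfrak S}

\begin{document}

\title[Gromov's Multiplicity Problem via Constraints]
{Multiple Points on Polyhedra and Counterexamples to Gromov's Multiplicity Problem, via Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}


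\begin{abstract}
Gromov asked whether, for $r$ not a prime power, every compactum of dimension $(r-1)c$ can be mapped to $\R^{rc}$ with fewer than $r$ points in each fiber. With the ``constraint method'' of Blagojevi\'c, Frick and Ziegler we give a short proof that this is true for polyhedra if $c>2r$, and we show that it is false for compacta: The Menger compactum is a counterexample for $r=6$ and $c\le2$, and for $r=33,65,129,\dots$ and every~$c$.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Hurewicz's Multiplicity Theorem} \cite{Hurewicz} from 1933 states that every compactum (compact metric space) of dimension $k<d$ has a continuous map to $\R^d$ whose fibers have at most $d/(d-k)$ points. Thus fibers with $r$ points can be avoided unless $k\ge\frac{r-1}{r}d$. For a prime power~$r$ this threshold is exact, by the \emph{Generalized Van Kampen--Flores Theorem} of Sarkaria \cite{Sarkaria} and Volovikov \cite{Volovikov}: If $k\ge\frac{r-1}{r}d$, then every map from the $k$-skeleton of a large simplex to $\R^d$ identifies points from $r$ pairwise disjoint faces. In 2010 Gromov \cite[Sect.~2.9c]{Gromov} asked what happens for other~$r$. We state his question in the form recorded by Avvakumov, Mabillard, Skopenkov \& Wagner~\cite{AMSW}.

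\begin{problem*}
Let $r$ be an integer that is not a prime power, and let $c\ge1$. Does every compactum of dimension $(r-1)c$ admit a continuous map to $\R^{rc}$ all of whose fibers have fewer than $r$ points?
\end{problem*}

The work that led to the counterexamples to the Topological Tverberg Conjecture \cite{Frick,BFZ19} suggests a positive answer. For such $r$ and $c\ge3$, the results of \"Ozaydin \cite{Oezaydin} and of Mabillard \& Wagner \cite{MW} give a map from any simplicial complex of dimension $(r-1)c$ to $\R^{rc}$ that identifies no $r$ points from \emph{pairwise disjoint faces}; see \cite[Thm.~4.1]{BFZ19}. This was extended to $c=2$ in \cite{AMSW}, and to $k$-dimensional complexes in $\R^d$ with $rd\ge(r+1)k+3$ by Avvakumov, Karasev \& Skopenkov~\cite{AKS}. None of these theorems controls coincidences among faces that meet. In the opposite direction there are intersection theorems for all $r$, most recently by Avvakumov \& Karasev \cite{AK}, but they concern maps that are affine on faces. To our knowledge Gromov's problem has remained open, even for polyhedra.

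The ``constraint method'' of Blagojevi\'c, Frick \& Ziegler \cite{BFZ14,BFZ19}, anticipated by Gromov \cite{Gromov}, uses some coordinates of a test map to confine its zeros to a convenient part of the configuration space. Typically one equalizes the distances of several points from a skeleton, and a dimension count for one of the points then applies to all of them.

We begin in Section~\ref{sec:polyhedra} with a simple use of constraints, which answers Gromov's question positively for polyhedra when $c>2r$. It needs no Whitney trick.

Our main result is that the answer for compacta is negative. We prove a version of the constraint method with parameters (Section~\ref{sec:ingredients}), and use it to split the two points of a double point into clusters. The size of the clusters depends on the map, which is why \"Ozaydin's theorem does not stand in the way. In Section~\ref{sec:counter} we conclude that every map from the $(r-1)c$-dimensional Menger compactum to $\R^{rc}$ has a fiber with at least $r$ points if $r=2^a+1$, and also if $r=2^a+2^b$ and $c\le2$. The smallest counterexample is a $5$-dimensional compactum all of whose maps to $\R^6$ have a $6$-fold point. We do not decide every pair $(r,c)$; Section~\ref{sec:sharp} describes what is left and ends with a conjecture.

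\section{Constraints, for polyhedra}\label{sec:polyhedra}

Let $W_r\subset\R^r$ be the hyperplane of vectors with coordinate sum zero, on which $\Sym_r$ acts by permuting coordinates. Avvakumov, Karasev \& Skopenkov \cite{AKS} strengthened \"Ozaydin's theorem as follows: \emph{If $r$ is not a prime power, then every finite simplicial complex with a free simplicial $\Sym_r$-action has an equivariant map to the unit sphere $S(W_r^{\oplus2})$.} The space $F(\R^N,r)$ of $r$-tuples of distinct points in $\R^N$ is equivariantly homotopy equivalent to such a complex \cite{BZ}. So for every $N$ there is an $\Sym_r$-equivariant map
\[
\Phi=(\Phi_1,\dots,\Phi_r)\colon F(\R^N,r)\longrightarrow S(W_r^{\oplus2})\subset(\R^2)^r .
\]
We will spend $d-2$ coordinates on a constraint, which ensures that an $r$-fold coincidence is determined by any one of its points. The last two coordinates are then read off from~$\Phi$.

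\begin{theorem}\label{thm:polyhedra}
Let $r\ge6$ be an integer that is not a prime power, and let $k,d\ge1$ satisfy $(r+1)k<r(d-2)$. Then every compact polyhedron $K$ of dimension $k$ has a continuous map to $\R^d$ all of whose fibers have fewer than $r$ points. In particular this holds for $k=(r-1)c$ and $d=rc$ if $c>2r$.
\end{theorem}

\begin{proof}
Let $K\subset\R^N$. Let $\Sigma$ be the set of pairs $(x,\xi)$ such that $\xi=\lim(x_i-x_i')/|x_i-x_i'|$ for some sequences $x_i\ne x_i'$ in $K$ that both converge to~$x$. It is a semialgebraic subset of the closure of a $2k$-dimensional semialgebraic set, so $\dim\Sigma\le2k$; see \cite[Sect.~2.8]{BCR}. For polynomial maps $p\colon\R^N\to\R^{d-2}$ of degree at most $r$ consider the conditions
\begin{enumerate}[(i)]
\item $p(x_0)=\dots=p(x_r)$, where $x_0,\dots,x_r\in K$ are distinct,
\item $p(x_1)=\dots=p(x_r)$ and $dp_{x_1}(\xi)=0$, where $x_1,\dots,x_r\in K$ are distinct and $(x_1,\xi)\in\Sigma$.
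\end{enumerate}
For fixed points and fixed $\xi$, each of them defines a linear subspace of codimension $r(d-2)$. This is Hermite interpolation in one variable, applied to a linear form that separates the points and does not vanish on~$\xi$. In both cases the data range over a semialgebraic set of dimension at most $(r+1)k<r(d-2)$. Hence some $p$ satisfies neither (i) nor (ii) for any data. From now on $p$ denotes its restriction to~$K$. All its fibers have at most $r$ points, and it is injective near each point of a fiber with exactly $r$ points.

Let $A\subset\R^{d-2}$ be the set of values with exactly $r$ preimages. Given $y\in A$, choose disjoint compact neighborhoods $K_1,\dots,K_r$ of its preimages on which $p$ is injective, and an open neighborhood $O$ of $y$ with $p^{-1}(O)\subseteq K_1\cup\dots\cup K_r$. Then $A\cap O=O\cap p(K_1)\cap\dots\cap p(K_r)$. Thus $A'=\overline A\setminus A$ is closed, and near $y$ the $r$ preimages of a point of $A$ depend continuously on that point.

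For $x\in p^{-1}(A)$ let $x,x_2,\dots,x_r$ be the points in the fiber of $x$, and set
\[
g(x)=\min\{1,\dist(p(x),A')\}\cdot\Phi_1(x,x_2,\dots,x_r)\in\R^2 .
\]
By equivariance this does not depend on the order of $x_2,\dots,x_r$. With $g=0$ on $p^{-1}(A')$ we get a continuous function on the closed set $p^{-1}(\overline A)$, which we extend to $K$ by Tietze's theorem. If $\{x_1,\dots,x_r\}$ is a fiber of $p$, then $(g(x_1),\dots,g(x_r))$ is a positive multiple of $\Phi(x_1,\dots,x_r)$, so its entries are not all equal. Therefore $(p,g)\colon K\to\R^d$ is the required map.
\end{proof}

\section{Three Ingredients for Compacta}\label{sec:ingredients}

We write $M^k$ for the $k$-dimensional Menger compactum in $\R^{2k+1}$. Every separable metric space of dimension at most $k$ embeds into it \cite[Ch.~1]{Engelking}. We will work with one such space, which is assembled from skeleta.

Fix $k\ge1$ and an integer $N\ge2(k+1)$. The lattice $2^{-\lambda}\Z^N$ divides $\R^N$ into closed cubes, whose faces we call the \emph{cells of level}~$\lambda$. A \emph{cubical set} is a finite union of cells, and likewise in $\R^N\times\R^N$. A \emph{box} is a product of $N$ nondegenerate bounded intervals with dyadic endpoints. Let $X_\lambda$ be the union of all cells of level $\lambda$ of dimension at most $k$, and let
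\[
X=X_0\cup X_1\cup X_2\cup\cdots\subset\R^N
\]
with the Euclidean topology. By the countable sum theorem $\dim X=k$, so $X$ embeds into~$M^k$.

Throughout Sections~\ref{sec:ingredients} and~\ref{sec:counter} we consider a continuous map $f\colon X\to\R^d$ and its coincidence set
\[
Z=\{(x,y)\in X\times X: f(x)=f(y)\}.
\]
Homology and cohomology are singular, with coefficients in~$\F_2$.

For $G=(\Z/2)^a$ of order $q\ge2$, let $W_G\subset\R^G$ consist of the vectors with coordinate sum zero. Its mod~$2$ Euler class $e\in H^{q-1}(\B G)$ is the product of all nonzero linear forms in the polynomial ring $H^*(\B G)$, so no power of $e$ vanishes. Let $S(G,n)$ be the join of $(q-1)(n+1)+1$ copies of~$G$. This free $G$-complex has dimension $(q-1)(n+1)$, and its reduced homology vanishes below that dimension. Consequently
\begin{equation}\label{eq:euler}
e^{n+1}\ne0\quad\text{in}\quad H^*(S(G,n)/G).
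\end{equation}
\smallskip

\noindent
\textbf{Ingredient 1: Constraints move a family of clusters into a skeleton.}
The next two lemmas are a version with parameters of the derivation of the Generalized Van Kampen--Flores Theorem in \cite{Gromov} and \cite[Sect.~3]{BFZ19}. General position takes over the role of counting vertices.

\begin{lemma}\label{lem:split}
Let $G=(\Z/2)^a$ have order $q\ge2$, where $q(k+1)\le N$. Let $S$ be a finite free $G$-complex and $E\subset\R^N$ a cubical set with $\dim E+\dim S<q(k+1)$, and let $\delta>0$. Then for every sufficiently large $\lambda$ there are a $G$-invariant open set $C\subseteq E\times S$, a continuous map $\psi\colon C\to X_\lambda$, a $G$-equivariant map $h\colon E\times S\to W_G$, and a number $\eta>0$, such that
\begin{enumerate}[\rm(a)]
\item $|\psi(v,s)-v|<\delta$ for all $(v,s)\in C$,
\item for each $(v,s)\in C$ the $q$ points $\psi(v,gs)$, $g\in G$, have pairwise distances at least $\eta$,
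\item all zeros of $h$ lie in $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_\lambda^*$ be the dual skeleton, that is, the set of points with at least $k+1$ coordinates in $2^{-\lambda}(\Z+\frac12)$. It is closed, and it is a countable union of affine subspaces of codimension $k+1$. There is a continuous map $\rho\colon\R^N\setminus X_\lambda^*\to X_\lambda$ that keeps every point in its cube. Indeed, let $t_i\in[0,1]$ be the distance of the $i$-th coordinate from $2^{-\lambda}(\Z+\frac12)$, in units of $2^{-\lambda-1}$, and let $t>0$ be the $(k+1)$-st smallest of the~$t_i$. Then $\rho$ moves each coordinate towards the nearest point of $2^{-\lambda}\Z$ until $t_i$ has become $\min\{1,t_i/t\}$.

Triangulate $E\times S$ equivariantly and so finely that every simplex is disjoint from its other translates and projects to a subset of $E$ of diameter less than $\delta/3$. Send each vertex $(v,s)$ to a generic point within $\delta/3$ of $v$, and extend affinely to a map $\varphi\colon E\times S\to\R^N$. On any one simplex,
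\[
(v,s)\longmapsto(\varphi(v,gs))_{g\in G}\in(\R^N)^G
\]
is an affine map whose values on the vertices are chosen independently. So we may assume that it misses a prescribed countable family of affine subspaces of codimension greater than $\dim(E\times S)$. We arrange in this way that the $q$ points $\varphi(v,gs)$ are always distinct, and that for no $\lambda$ do all of them lie in~$X_\lambda^*$. By compactness their pairwise distances are at least $3\eta$ for some $\eta>0$.

Let $\lambda$ be so large that the cubes have diameter less than $\min\{\eta,\delta/3\}$. Let $C$ be the set of all $(v,s)$ for which none of the points $\varphi(v,gs)$ lies in $X_\lambda^*$, and let $\psi=\rho\circ\varphi$. Then (a) and (b) hold. As the constraint function $h$ we take the orthogonal projection to $W_G$ of
\[
\big(\dist(\varphi(v,gs),X_\lambda^*)\big)_{g\in G}.
\]
At a zero of $h$ these $q$ distances agree. At least one of them is positive, so all are, and this is~(c).
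\end{proof}

\begin{lemma}\label{lem:constraint}
Let a finite group $G$ act freely on a finite complex $S$ and trivially on a compact polyhedron~$T$, and let $T_0\subseteq T$ be open. Let $h\colon T\times S\to W$ be an equivariant map to a real representation with mod~$2$ Euler class $e$, and let $C$ be an invariant open set that contains all zeros of~$h$. If a class
\[
\alpha\in H_G^*(T\times S,T_0\times S)=H^*(T,T_0)\otimes H^*(S/G)
\]
satisfies $\alpha e\ne0$, then its restriction to $(C,C\cap(T_0\times S))$ is nonzero.
\end{lemma}

\begin{proof}
Otherwise, by excision, $\alpha$ comes from a class relative to the open set $C\cup(T_0\times S)$. The class $e$ comes from a class relative to the open set $\{h\ne0\}$. These two sets cover $T\times S$, so $\alpha e=0$.
\end{proof}
\smallskip

\noindent
\textbf{Ingredient 2: The double points carry a cohomology class.}
To avoid wild singular cycles, let $Y$ be the set $X\times X$ with the direct limit topology of the subspaces $X_\lambda\times X_\lambda$. Every compact subset of $Y$ lies in one of these subspaces, and $Z$ is closed in~$Y$. Call two open boxes $U,V$ \emph{separated} if their closures are disjoint. For such boxes we write
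\[
\mathcal H^n(U,V)=H^n\big(Y\cap(U\times V),\,(Y\setminus Z)\cap(U\times V)\big).
\]
The map $(x,y)\mapsto f(x)-f(y)$ pulls back the generator of $H^d(\R^d,\R^d\setminus\{0\})$ to the \emph{Thom class} $\tau\in\mathcal H^d(U,V)$. This class may vanish for all $U$ and $V$, for example if $f(X)$ lies in a hyperplane. In that case a class of lower degree takes its place.

\begin{lemma}\label{lem:class}
If $d\le2k$, then there are separated boxes $U,V$ for which one of the following holds:
\begin{enumerate}[\rm(A)]
\item $\mathcal H^n(U,V)\ne0$ for some $n<d$,
\item $\tau\ne0$ in $\mathcal H^d(U,V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega\subset Y$ be the complement of the diagonal, on which $G=\Z/2$ acts freely by exchanging the factors. Apply Lemma~\ref{lem:split} to a vertex $E$ and the sphere $S=S(G,d)$, whose dimension is $d+1<2(k+1)$. By \eqref{eq:euler} and Lemma~\ref{lem:constraint} we have $e^d\ne0$ on~$C$. Since $s\mapsto(\psi(s),\psi(-s))$ is an equivariant map $C\to\Omega$, also $e^d\ne0$ in $H_G^d(\Omega)$. This class is the image of the equivariant Thom class $\tau_G\in H_G^d(\Omega,\Omega\setminus Z)$ of the map $f(x)-f(y)$. Hence $\tau_G\ne0$.

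Suppose that (A) fails for all separated boxes. The open sets $Y\cap(U\times V)$ cover $\Omega$, and the intersection of two of them is empty or of the same form. Mayer--Vietoris sequences for finite unions show that $H_n(\Omega,\Omega\setminus Z)=0$ for $n<d$, and that $H_d(\Omega,\Omega\setminus Z)$ is generated by cycles that lie in single sets of the cover. By the Gysin sequence of the double covering, the first statement implies that $H_G^d(\Omega,\Omega\setminus Z)\to H^d(\Omega,\Omega\setminus Z)$ is injective. So the Thom class is nonzero on $(\Omega,\Omega\setminus Z)$, and the second statement yields~(B).
\end{proof}
\smallskip

\noindent
\textbf{Ingredient 3: Finite fibers allow us to trade dimensions between the two points.}
A \emph{grid of dimension} $\ell\le k$ is the $\ell$-skeleton $K$ of a closed box $B$ that is subdivided into cubes of some level. Every cubical set of dimension at most $\ell$ in an open box $U$ is contained in such a grid inside~$U$. Call a set $O$ \emph{small} if it is a finite union of pairwise disjoint open boxes, each of whose sides is shorter than every side of~$B$. Finite intersections of small sets are small, and for small $O$
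\begin{equation}\label{eq:grid}
H_j(K,K\setminus O)=0\quad\text{for }j<\ell .
\end{equation}
Indeed, $B/(B\setminus O)$ is a cell complex whose open cells are the intersections of the open cells of $B$ with the boxes of $O$, and $K/(K\setminus O)$ is its $\ell$-skeleton. Each box of $O$ that meets $B$ does so in a product of open or half-open intervals. So $B/(B\setminus O)$ is a wedge of $N$-spheres and contractible spaces, which gives~\eqref{eq:grid}.

\begin{lemma}\label{lem:support}
Assume that all fibers of $f$ are finite. Let $K$ be a grid of dimension $\ell$, let $E$ be a cubical set of dimension at most $k$ in an open box $V$, and let $T_0\subseteq K\times E$ be a set whose closure misses~$Z$. Then there are $\delta>0$, a cubical set $Q\subset V$ that contains the $\delta$-neighborhood of $E$, and a cubical set $R\subseteq K\times Q$, such that
\begin{enumerate}[\rm(a)]
\item $R\cap Z=\emptyset$,
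\item $(x,y)\in R$ whenever $(x,v)\in T_0$ and $|y-v|<\delta$,
\item if $Q^i$ denotes the $i$-skeleton of $Q$ at any sufficiently large level, then
\[
H_j\big(R\cup(K\times Q^i),\,R\cup(K\times Q^{i-1})\big)=0\quad\text{for }j<\ell+i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in E$ the set $K\cap f^{-1}(f(v))$ is finite. So it is contained in a small set $O_v$ for which there is an open neighborhood $V_v\subseteq V$ of $v$ with $(O_v\times V_v)\cap T_0=\emptyset$. The compact set $f(K\setminus O_v)$ misses $f(v)$. After shrinking $V_v$ we may therefore assume that
\begin{equation}\label{eq:miss}
f(x)\ne f(y)\quad\text{for }x\in K\setminus O_v\text{ and }y\in V_v\cap X .
\end{equation}
Choose a finite subcover $V_1,\dots,V_m$ of $E$, with associated small sets $O_1,\dots,O_m$. Choose a level whose cubes have a diameter $D$ so small that the closed ball of radius $2D$ around any point of $E$ lies in some~$V_\nu$. Let $Q$ be the union of the cubes that meet $E$, and choose $\delta<D$ such that $Q$ contains the $\delta$-neighborhood of~$E$. For the cells $\sigma$ of $Q$ put
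\[
O_\sigma=\bigcap_{\nu:\,\sigma\subset V_\nu}O_\nu,\qquad\text{and let}\qquad R=\bigcup_\sigma\,(K\setminus O_\sigma)\times\sigma .
\]
Then (a) follows from \eqref{eq:miss}. For (b), let $V_\nu$ contain the ball of radius $2D$ around $v$, and let $\sigma$ be a cube of $Q$ that contains~$y$. Then $x\notin O_\nu$ and $\sigma\subset V_\nu$, so $x\notin O_\sigma$.

If $\sigma'$ is a face of $\sigma$, then $O_{\sigma'}\subseteq O_\sigma$. Hence over the relative interior of $\sigma$ the fiber of $R$ is exactly $K\setminus O_\sigma$. At any finer level the fiber over each open cell is thus constant as well, and it is the complement of a small set. The group in (c) is therefore a direct sum of groups $H_{j-i}(K,K\setminus O_\sigma)$, one for each $i$-cell, and these vanish by~\eqref{eq:grid}.
\end{proof}

Let $\theta\in\mathcal H^n(U,V)$, and let $E_1\subset U$ and $E_2\subset V$ be cubical sets of dimension at most~$k$. We say that $\theta$ is \emph{nonzero on} $E_1\times E_2$ if it restricts to a nonzero class of $H^n(E_1\times E_2,(E_1\times E_2)\setminus Z)$. A nonzero class takes the value $1$ on some relative cycle, and cycles have compact support. So it is nonzero on a product of two grids of dimension~$k$.

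\begin{lemma}\label{lem:trade}
Assume that all fibers of $f$ are finite. If $\theta\in\mathcal H^n(U,V)$ is nonzero on $K\times E_0$, where $K$ is a grid of dimension $\ell$, then it is nonzero on $K\times E$ for some cubical set $E\subset V$ with $\dim E\le\min\{k,n-\ell\}$. In particular $n\ge\ell$. The same holds with the two factors exchanged.
\end{lemma}

\begin{proof}
Let $z$ be a relative cycle in $K\times E_0$ with $\langle\theta,z\rangle=1$. Apply Lemma~\ref{lem:support} to $E_0$ and the support $T_0$ of $\partial z$, and take a level with $E_0\subseteq Q^k$. By (b), $z$ is a cycle of the pair $(K\times Q^k,R\cap(K\times Q^k))$, and by (a) the class $\theta$ restricts to this pair. By (c), applied to $i=k,k-1,\dots,n-\ell+1$, the cycle $z$ is homologous in this pair to a cycle in $K\times Q^{\min\{k,n-\ell\}}$.
\end{proof}

\section{Counterexamples to Gromov's Multiplicity Problem}\label{sec:counter}

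We now combine the three ingredients in two ways. First we keep one point of a double point fixed and split the other one into $q$ points. This works for an arbitrary class, with the help of Steenrod's external power \cite[Ch.~VII]{SE}, which we recall.

Let $G=(\Z/2)^a$ have order $q$. For a CW pair $(A,A_0)$, let $(A,A_0)^G$ denote the pair formed by $A^G$ and the subspace of tuples with at least one entry in~$A_0$. There is a natural operation
\[
P\colon H^n(A,A_0)\longrightarrow H_G^{qn}\big((A,A_0)^G\big)
\]
such that $P(\theta)$ becomes $\theta\times\dots\times\theta$ when the action is forgotten. For $n\ge1$ its restriction along the diagonal $\Delta\colon A\to A^G$ has the form
\begin{equation}\label{eq:power}
\Delta^*P(\theta)=\theta\otimes e^n+\big(\text{terms in }H^{j}(A,A_0)\otimes H^*(\B G)\text{ with }j>n\big).
\end{equation}
By naturality it suffices to check this for the fundamental class of $K(\F_2,n)$. The reduced cohomology of that space vanishes below degree $n$, and in degree $n$ it is detected on~$S^n$. For the generator of $H^n(S^n,\mathrm{pt})$ the external power is the Thom class of $(\R^n)^G=\R^n\oplus W_G^{\oplus n}$, which restricts to $\theta\otimes e^n$.

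\begin{proposition}\label{prop:one}
Let $q\ge2$ be a power of two with $q(k+1)\le N$. If $\mathcal H^n(U,V)\ne0$ for some separated boxes $U,V$ and some $n$ with $q(n-k)\le k$, then $f$ has a fiber with at least $q+1$ points.
\end{proposition}

\begin{proof}
Suppose that all fibers have at most $q$ points, and let $0\ne\theta\in\mathcal H^n(U,V)$. By Lemma~\ref{lem:trade}, $\theta$ is nonzero on $T=K\times E$, where $K\subset U$ is a grid of dimension $k$ and $E\subset V$ has dimension at most $n-k$. Note that $k\le n<2k$. Choose an open set $T_0\subseteq T$ whose closure misses $Z$, such that $\theta\ne0$ in $H^n(T,T_0)$. A neighborhood of the boundary of a cycle that detects $\theta$ will do. Let $\delta$, $Q$ and $R$ be given by Lemma~\ref{lem:support}.

Let $G$ be the elementary abelian group of order $q$, and let $S=S(G,n)$. Then
\[
\dim E+\dim S\le(n-k)+(q-1)(n+1)=q(n-k)+(q-1)(k+1)<q(k+1).
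\]
So Lemma~\ref{lem:split} provides $C$, $\psi$, $h$ and $\eta$. We take its level $\lambda$ so large that Lemma~\ref{lem:support}(c) holds and $L=Q^k$ contains~$E$. The map $\psi$ takes values in $Q\cap X_\lambda=L$.

Put $R_L=R\cap(K\times L)$. Since $R$ misses $Z$, the class $\theta$ restricts to a class $\theta_L\in H^n(K\times L,R_L)$. By Lemma~\ref{lem:support}(c) the cohomology of $(K\times Q,R\cup(K\times L))$ vanishes in degrees up to $2k$, and $n+1\le2k$. Hence $\theta_L$ extends to a class
\[
\Theta\in H^n(K\times Q,R).
\]
Let $\alpha\in H^*(T,T_0)\otimes H^*(S/G)$ be the image of $\Delta^*P(\Theta)$. By \eqref{eq:power} and \eqref{eq:euler}, the component of $\alpha e$ in $H^n(T,T_0)\otimes H^*(S/G)$ is $\theta\otimes e^{n+1}\ne0$. Write $C'=K\times C\subseteq T\times S$ and $C_0'=C'\cap(T_0\times S)$. Lemma~\ref{lem:constraint} shows that
\begin{equation}\label{eq:nonzero}
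\alpha\ne0\quad\text{in}\quad H_G^*(C',C_0').
\end{equation}

On the other hand, consider the equivariant map
\[
\Psi\colon(C',C_0')\longrightarrow(K\times L,R_L)^G,\qquad(x,v,s)\longmapsto\big((x,\psi(v,gs))\big)_{g\in G}.
\]
Move each $\psi(v,gs)$ to $v$ along a straight line. By Lemmas~\ref{lem:split}(a) and~\ref{lem:support}(b), this is an equivariant homotopy of maps into the pair $(K\times Q,R)^G$, and it ends in the diagonal map. Thus the class in \eqref{eq:nonzero} equals $\Psi^*P(\theta_L)$.

The image of $\Psi$ lies in the compact set of all tuples $((x,y_g))_{g\in G}$ with $x\in K$ and with points $y_g\in L$ at pairwise distances at least~$\eta$. Since $K\cap L=\emptyset$, such a tuple involves $q+1$ distinct points of $X$, so one of its entries lies outside~$Z$. By compactness there is a cubical set $R'$ with $R_L\subseteq R'\subseteq(K\times L)\setminus Z$ that contains an entry of every such tuple. Now $\theta_L$ is the restriction of a class $\theta'\in H^n(K\times L,R')$, and $\Psi$ maps all of $C'$ into the subspace of the pair $(K\times L,R')^G$. Therefore $\Psi^*P(\theta_L)=\Psi^*P(\theta')=0$, which contradicts~\eqref{eq:nonzero}.
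\end{proof}

If the class at hand is the Thom class, then both points can be split at the same time.

\begin{proposition}\label{prop:two}
Let $c=d-k\ge1$, and let $q_1,q_2\ge2$ be powers of two with $(q_1+q_2)c\le d$ and $q_i(k+1)\le N$. If $\tau\ne0$ in $\mathcal H^d(U,V)$ for some separated boxes $U,V$, then $f$ has a fiber with at least $r=q_1+q_2$ points.
\end{proposition}

\begin{proof}
Suppose that all fibers have fewer than $r$ points. By Lemma~\ref{lem:trade}, with the factors exchanged, $\tau$ is nonzero on a product whose first factor has dimension at most~$c$. Since $c\le d-q_1c\le k$, we can enlarge this factor to a grid $E_1\subset U$ of dimension $d-q_1c$. A second application of Lemma~\ref{lem:trade} shows that $\tau$ is nonzero on $T=E_1\times E_2$ for some $E_2\subset V$ with $\dim E_2\le q_1c\le d-q_2c$.

Choose $\varepsilon>0$ such that $\tau\ne0$ in $H^d(T,T_0)$, where
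\[
T_0=\{(v_1,v_2)\in T:|f(v_1)-f(v_2)|>2\varepsilon\}.
\]
As the $E_i$ are compact, there is $\delta>0$ such that their $\delta$-neighborhoods are disjoint, and $|f(y)-f(v)|<\varepsilon$ whenever $v\in E_1\cup E_2$ and $y\in X$ satisfy $|y-v|<\delta$.

Let $G_i$ be the elementary abelian group of order $q_i$, with Euler class $e_i$, and let $S_i=S(G_i,d)$. Then
\[
\dim E_i+\dim S_i\le d-q_ic+(q_i-1)(d+1)=q_i(k+1)-1,
\]
so Lemma~\ref{lem:split} provides $C_i$, $\psi_i$ and $h_i$. Put $G=G_1\times G_2$, $S=S_1\times S_2$, and $C=C_1\times C_2\subseteq T\times S$. Each point of $C$ yields $r$ distinct points $\psi_i(v_i,gs_i)$ of $X$, for $i=1,2$ and $g\in G_i$. Their values under $f$ define a $G$-equivariant map
\[
F\colon C\longrightarrow(\R^d)^r/\text{diagonal}\ \cong\ \R^d\oplus W_{G_1}^{\oplus d}\oplus W_{G_2}^{\oplus d},
\]
whose first component is the difference of the mean values on the two clusters. By assumption $F$ has no zero. So it pulls back the equivariant Thom class of the target to zero in $H_G^*(C,C\cap(T_0\times S))$.

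The straight-line homotopy from $F$ to $(f(v_1)-f(v_2),0,0)$ is equivariant, and over $T_0$ its first component never vanishes. Hence this pullback is also the restriction of $\alpha=\tau\otimes e_1^de_2^d$. But $\alpha e_1e_2\ne0$ by \eqref{eq:euler}, and $C$ contains all zeros of $(h_1,h_2)$. This contradicts Lemma~\ref{lem:constraint}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $1\le k<d$, and let $r$ be an integer with $k\ge\frac{r-1}{r}d$. Assume that, for some integers $a,b\ge1$,
\begin{enumerate}[\rm(i)]
\item $r=2^a+1$, or
\item $r=2^a+2^b$ and $d-k\le2$.
\end{enumerate}
Then every continuous map $M^k\to\R^d$ has a fiber with at least $r$ points.
\end{theorem}

\begin{proof}
Take $N=2r(k+1)$, embed $X$ into $M^k$, and let $f$ be the restriction of the given map to~$X$. With $c=d-k$ the hypothesis reads $(r-1)c\le k$, or equivalently $rc\le d$. In particular $d\le2k$, so Lemma~\ref{lem:class} applies.

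In case (i), both alternatives of that lemma give $\mathcal H^n(U,V)\ne0$ for some $n\le d$. For $q=r-1$ we have $q(n-k)\le qc\le k$, and Proposition~\ref{prop:one} completes the proof.

In case (ii), alternative (B) is covered by Proposition~\ref{prop:two}. So assume that $\mathcal H^n(U,V)\ne0$ for some $n<d$. Let $q$ be the power of two with $r-1\le q<2(r-1)$. If $c=1$, then $q(n-k)\le0$. If $c=2$, then $q(n-k)\le q<2(r-1)\le k$. In either case Proposition~\ref{prop:one} yields a fiber with at least $q+1\ge r$ points.
\end{proof}

\begin{corollary}\label{cor:gromov}
The answer to Gromov's Multiplicity Problem is negative. The compactum $M^{(r-1)c}$ is a counterexample for every $c\ge1$ if $r=2^a+1$ is not a prime power, and for $c\in\{1,2\}$ if $r=2^a+2^b$ with $a>b\ge1$.
\end{corollary}

The first family contains $r=33$, $65$ and $129$. It is infinite, as $2^a+1$ is divisible by $33$ whenever $a$ is an odd multiple of~$5$. The second family begins with $r=6,10,12,18,20,24$. Thus all maps $M^5\to\R^6$ and $M^{10}\to\R^{12}$ have a $6$-fold point, and all maps $M^{96}\to\R^{99}$ have a $33$-fold point.

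\begin{remark}
For $r=33$ and $c\ge67$, Theorems~\ref{thm:polyhedra} and~\ref{thm:main} apply simultaneously. Every compact polyhedron of dimension $32c$ then maps to $\R^{33c}$ with at most $32$ points in each fiber, while $M^{32c}$ does not. Moreover, for every $\varepsilon>0$ the compactum $M^{32c}$ maps to a polyhedron of the same dimension with fibers of diameter less than~$\varepsilon$; see \cite[Ch.~1]{Engelking}. By composition we obtain a map $M^{32c}\to\R^{33c}$ that does not identify any $33$ points with pairwise distances at least~$\varepsilon$. So the separation of the points in Theorem~\ref{thm:main} has no lower bound that is independent of the map. For a prime power $r$ such a bound exists, by the Generalized Van Kampen--Flores Theorem.
\end{remark}

\section{How sharp is Hurewicz's theorem?}\label{sec:sharp}

For $1\le k<d$ let $\mu(k,d)$ be the least integer such that every $k$-dimensional compactum has a continuous map to $\R^d$ with at most $\mu(k,d)$ points in each fiber. By universality it suffices to consider~$M^k$. Hurewicz's theorem says that $\mu(k,d)\le\lfloor d/(d-k)\rfloor$. Theorem~\ref{thm:main} and the Generalized Van Kampen--Flores Theorem give the following cases of equality.

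\begin{corollary}
Let $r=\lfloor d/(d-k)\rfloor$. Then $\mu(k,d)=r$ if $r$ is a prime power, if $r-1$ is a power of two, or if $d-k\le2$ and $r$ is a sum of two powers of two. In particular, $\mu(k,d)=r$ whenever $d-k\le2$ and $r\le13$.
\end{corollary}

To reach all $r$ one would like to continue by splitting a single point of a cluster. This requires ordering the cluster. As in Lemma~\ref{lem:class}, the Thom class may be lost in that step and replaced by a class of lower degree. Proposition~\ref{prop:one} can use such a class when it lives on pairs of points, but we have no analogue for longer tuples. The smallest multiplicity that our results leave undecided is $r=6$, in codimension at least three; the first case is that of maps $M^{15}\to\R^{18}$.

We end with the statement that would settle all remaining cases.

\begin{conjecture}
For all $1\le k<d$,
\[
\mu(k,d)=\Big\lfloor\frac{d}{d-k}\Big\rfloor .
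\]
\end{conjecture}

\end{document}
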